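# The proportion of periodic points over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a finite surjective endomorphism of a smooth variety over a finite field or a number field. We prove an asymptotic formula for the proportion of periodic points of $f$ over large finite fields: it is a continuous function of the Frobenius element, up to $o(1)$. No hypothesis on degree, ramification or critical orbits is needed. We give a criterion for this function to vanish, and compute it for all quadratic maps in characteristic $\ne2$ other than power, Chebyshev and Lattès maps. We disprove the conjecture that only Chebyshev and Lattès maps have positive geometric fixed-point proportion. Finally, we show that eventual stability alone forces the prime divisors of an orbit to have density zero, for a class of maps containing all postcritically infinite quadratic polynomials.

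## 1. Introduction

Let $k$ be a finite field or a number field, $X$ a smooth geometrically irreducible variety over $k$, and $f:X\to X$ a finite surjective morphism of separable degree $d$. Let $\mathbb F$ range over the finite extensions of $k$ in the first case, and over the residue fields of $k$ at primes of good reduction in the second. Let $\sigma_{\mathbb F}\in G_k=\operatorname{Gal}(\bar k/k)$ be a Frobenius element for $\mathbb F$, and put
$$a(\mathbb F)=\frac{\#\operatorname{Per}(f,X(\mathbb F))}{\#X(\mathbb F)}.$$
For $X=\mathbb P^1$, Bridy, Jones, Kelsey and Lodge [BJKL, Questions 1.1 and 1.2] ask how $a(\mathbb F)$ varies as $\#\mathbb F\to\infty$.

Let $t$ be the generic point of $X$, and let $\Pi$ be the absolute Galois group of the function field $k(t)$. For $\sigma\in G_k$, give the coset of $\Pi$ above $\sigma$ its Haar probability measure, and define
$$\theta(\sigma)=\operatorname{Prob}\bigl(g\text{ fixes a point of }f^{-n}(t)\text{ for every }n \bigm| g|_{\bar k}=\sigma\bigr).$$
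Thus $\theta(1)$ is the fixed-point proportion of the geometric iterated monodromy group.

### Previous results

For $X=\mathbb P^1$, Chebotarev's theorem gives $\liminf a(\mathbb F)\le\theta(1)$ [JKMT, BJKL], and most work has aimed at proving $\theta(1)=0$. After Jones [J2] and [BJKL], Fariña-Asategui and Radi proved this for all tame polynomials other than Chebyshev polynomials [FR1]. Radi [R2] proved it for tame rational functions that are not dynamical pullbacks, assuming that the fixed-point process is a martingale. That assumption can fail [HZ]. Radi also determined $\liminf a(\mathbb F)$ for polynomials over number fields [R1].

Chebyshev maps [J2] and Lattès maps [FR2, Li] have $\theta(1)>0$. They are conjectured to be the only such maps ([FR1, Conjecture 7], restated in [R2, FR2]).

Less was known about the whole sequence $a(\mathbb F)$. There are results for maps coming from algebraic groups [MT, B+], and for maps with suitably independent infinite critical orbits [JKMT, Ju, HB]. The latter never occur over a finite field. The limit is also known to be zero for non-Chebyshev quadratic polynomials with strictly preperiodic critical point over fields of odd square order [BJKL].

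### New results

**Theorem A.** *For every $f$ as above, $\theta$ is continuous on $G_k$, and*
$$a(\mathbb F)=\theta(\sigma_{\mathbb F})+o(1)\qquad(\#\mathbb F\to\infty).$$

So the set of limit points of $a(\mathbb F)$ is exactly $\theta(G_k)$. For $k=\mathbb F_q$, the sequence $a(\mathbb F_{q^n})$ converges whenever $n\to\infty$ along a sequence that converges in $\widehat{\mathbb Z}$. The new content is the lower bound. It says that a point with a sufficiently long backward orbit is almost always periodic, with a length that does not depend on $\mathbb F$.

To describe the values of $\theta$, call a finite Galois extension of $\bar k(t)$ an *invariant cover* if it is isomorphic to its pullback by $f$. Let $\Gamma$ be the Galois group over $\bar k(t)$ of the compositum of all invariant covers.

A rational function $f$ is *Lattès* if $f\circ\pi=\pi\circ\tilde f$ for a self-map $\tilde f$ of a genus one curve and a nonconstant map $\pi$ to $\mathbb P^1$. Call $f$ *affine* if it is Lattès, or is the quotient by a finite group of $y^{\pm e}$ or of an additive polynomial plus a constant.

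**Theorem B.**

1. *If $\Gamma$ is finite, all values of $\theta$ are rational. If $X=\mathbb P^1$ and $d\ge2$, then $\Gamma$ is finite unless $f$ is affine.*
2. *Suppose $\Gamma=1$. Then $\theta$ takes values in $\{0,1,\frac12,\frac13,\dots\}$, and the following are equivalent:*
   - *$\theta(\sigma)>0$;*
   - *the number of $\sigma$-stable geometric components of $\{f^n(x)=f^n(y)\}$ is bounded in $n$;*
   - *for some $n$, one has $\operatorname{Per}(f,X(\mathbb F))=f^n(X(\mathbb F))$ for all large $\mathbb F$ with $\sigma_{\mathbb F}$ in a neighbourhood of $\sigma$.*
3. *If $d\ge2$ and no nontrivial invariant cover lies in $\bar k(\bigcup_nf^{-n}(t))$, then $\theta(1)=0$.*
4. *If the geometric monodromy group of $f$ is $A_d$ or $S_d$ with $d\ge5$, then $\theta\equiv0$, so $a(\mathbb F)\to0$.*

Part 3 is Radi's theorem without the tameness and martingale hypotheses, and in every dimension. For arbitrary $\Gamma$, Theorem 2.1 and formula (3.1) give a vanishing criterion like part 2.

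**Theorem C.** *Let $\operatorname{char}k\ne2$, and let $f\in k(x)$ have degree 2 and critical points $c_1,c_2$. Suppose $f$ is not Lattès and is not $\bar k$-conjugate to $x^{\pm2}$ or $x^2-2$. Then $\theta(\sigma)=0$, with exactly two exceptions:*

- *(a) If $f^2(c_1)=f^2(c_2)$ and $\sigma$ exchanges $c_1$ and $c_2$, then $\theta(\sigma)=1/2$.*
- *(b) If $f$ is conjugate to $(x^2+1)/(x^2-1)$ and $\sigma(\sqrt{-1})=-\sqrt{-1}$, then $\theta(\sigma)=1/4$.*

In particular $a(\mathbb F)\to0$ for every $x^2+c$ with $c\ne0,-2$. Case (a) occurs for $(x^2+4x+2)/2x$ modulo primes $p\equiv\pm3\pmod 8$. Case (b) explains the entries $0.250$ for $(x^2-2)/(x^2-1)$ over $\mathbb F_{3^7}$ and $\mathbb F_{3^9}$ in [BJKL, Table 1].

**Theorem D.** *For every odd $d\ge3$ there is $f\in\mathbb Q(x)$ of degree $d$ with an infinite critical orbit and $\theta(1)\ge1/2$. Hence Conjecture 7 of [FR1] is false. For $d=3$ one may take*
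$$f(x)=\frac{9x(x+3)^2}{(3x+1)^2},$$
*and then $\theta(\sigma)\ge1/2$ for all $\sigma$.*

Odoni introduced fixed-point proportions to study the primes dividing an orbit. A pair $(f,b)$ over a number field is *eventually stable* if the number of irreducible components of the divisor $(f^n)^*(b)$, counted with multiplicity, is bounded. Earlier zero-density theorems, such as [J1, Theorem 1.1] and [HJM], need both stability and special divisibility properties of the critical orbit. We remove the second requirement.

**Theorem E.** *Let $K$ be a number field. Suppose $f\in K(x)$ has a critical point of local degree 2 whose forward orbit is infinite and disjoint from the orbits of the other critical points. Let $a,b\in\mathbb P^1(K)$, with $(f,b)$ eventually stable and $b$ not in the orbit of $a$. Then the primes modulo which $b$ is periodic, or lies in the orbit of $a$, have density zero.*

**Corollary F.** *Let $f=x^2+c$, where $c\in\mathbb Q\setminus\{0,-1,-2\}$ has odd denominator. For all $a,b\in\mathbb Q$ with $b$ not in the orbit of $a$, the primes dividing some $f^n(a)-b$ have density zero.*

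The proof of Theorem A combines a mixing argument with an integer-valued martingale that exists for every $f$. Martingales were introduced to this subject by Jones. Mixing was used in a different form in [FR1, R2], where the role of Adams's dynamical pullbacks also appears.

We obtain no rate of convergence. In degree above two we give a criterion for $\theta(\sigma)>0$, not a list of maps. Eventual stability remains a hypothesis in Theorem E, and for general $f$ it can fail even at nonperiodic points [TZ].

## 2. Profinite groups with an open self-embedding

In this section $\Pi$ is any profinite group, and $\varphi:\Pi\to\Pi$ is a continuous injective homomorphism whose image is open of index $d$. Put $\Pi_n=\varphi^n(\Pi)$, and call $\Pi/\Pi_n$ *level $n$*. Let $\chi_n(g)$ be the number of fixed points of $g$ on level $n$. Put
$$Z_n=\{g:\chi_n(g)>0\},\qquad Z=\bigcap_nZ_n.$$
The sets $Z_n$ are clopen, decreasing and invariant under conjugation.

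Call an open normal subgroup $N$ *stable* if $\varphi^{-1}(N)=N$. If only $\varphi^{-r}(N)=N$, then $N$ contains the stable subgroup $\bigcap_{j<r}\varphi^{-j}(N)$. Let $\Delta$ be the intersection of all stable subgroups, and let $Q=\Pi/\Delta$.

For stable $N$, the map $\varphi$ is injective on $\Pi/N$, hence bijective. So $\varphi$ induces an automorphism of $Q$, and every locally constant function on $Q$ is $\varphi$-periodic. Moreover $\Pi_n\Delta=\Pi$ and $\Pi_n\cap\Delta=\varphi^n(\Delta)$. Thus $\Delta$ is transitive on every level, and $[\Delta:\varphi^n(\Delta)]=d^n$.

For $\xi\in Q$, let $\Pi^\xi$ be the corresponding coset of $\Delta$, with Haar probability measure $\mu_\xi$. Put
$$h_n(\xi)=\mu_\xi(Z_n),\qquad h(\xi)=\mu_\xi(Z),\qquad R_n(\xi)=\int\chi_n^2\,d\mu_\xi.$$
The functions $h_n$ are locally constant and decrease to $h$.

We use Burnside's lemma for cosets in the following form.

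> **(2.1)** Let $N$ be a closed normal subgroup of $\Pi$. On a finite $\Pi$-set, the average number of fixed points of the elements of $gN$ equals the number of $N$-orbits preserved by $g$.

In particular $\int\chi_n\,d\mu_\xi=1$, and $R_n(\xi)$ is the number of $\Delta$-orbits on pairs of points of level $n$ that are preserved by $\xi$.

**Theorem 2.1.** *The function $h$ is continuous, with values in $\{0,1,\frac12,\frac13,\dots\}$. For $\xi\in Q$ the following are equivalent.*

- *(a) $h(\xi)>0$.*
- *(b) There are $n$ and a $\varphi$-invariant clopen neighbourhood $V$ of $\xi$ such that $Z=Z_n$ over $V$.*
- *(c) The functions $\chi_n$ are uniformly bounded on $\Pi^\xi$.*
- *(d) The sequence $R_n(\xi)$ is bounded.*

We first prove a mixing lemma. Its second part is a version of Halmos's ergodicity criterion for automorphisms of compact groups [Ha].

**Lemma 2.2.** *Let $N$ be an open normal subgroup of $\Delta$.*

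1. *If $\varphi^{-r}(N)=N$ for some $r\ge1$, then $N=\Delta$.*
2. *For all large $n$, one has $N\varphi^{-n}(N)=\Delta$.*

*Proof.* (1) Intersecting the groups $\varphi^{-j}(N)$, we may assume $r=1$. Since $\Pi=\varphi(\Pi)\Delta$, the normal core of $N$ in $\Pi$ is $\bigcap_{a\in\Pi}\varphi(a)N\varphi(a)^{-1}$. This core is open in $\Delta$ and equals its own preimage under $\varphi$. So we may assume that $N$ is normal in $\Pi$.

Now $\varphi$ is bijective on the finite group $E=\Delta/N$ and on $Q$. A continuous section of $\Pi/N\to Q$ identifies the space $\Pi/N$ with $Q\times E$. In these coordinates
$$\varphi(\xi,e)=(\varphi(\xi),\,c(\xi)\varphi(e))$$
for a locally constant map $c:Q\to E$. Hence $\varphi$ induces a permutation of the finite set $(\Pi/N')\times E$ for every sufficiently small stable $N'$. Every clopen subset of $\Pi/N$ is therefore $\varphi$-periodic. So every open normal subgroup of $\Pi$ containing $N$ contains a stable subgroup, and thus contains $\Delta$. This gives $N=\Delta$.

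(2) Let $\rho$ be the complex regular representation of $\Delta/N$, viewed as a representation of $\Delta$. The number of irreducible summands of $\rho\circ\varphi^n$ is nondecreasing and bounded. So for some $n_0$ we have $\rho\circ\varphi^{n_0}=\bigoplus_i\rho_i$ with every $\rho_i\circ\varphi^j$ irreducible.

If $N\varphi^{-n}(N)\ne\Delta$, some nontrivial irreducible representation $\psi$ of $\Delta/N$ is trivial on $\varphi^{-n}(N)$. It then occurs in $\rho\circ\varphi^n$, which is a multiple of the regular representation of $\Delta/\varphi^{-n}(N)$.

Suppose this happens for infinitely many $n$. Then for some such $\psi$, some $i$ and some $j<j'$, we have $\psi\cong\rho_i\circ\varphi^j\cong\rho_i\circ\varphi^{j'}$. So $\psi\circ\varphi^{j'-j}\cong\psi$, and $\ker\psi$ contradicts (1). ∎

*Proof of Theorem 2.1.* Let $\mathcal N$ be the set of open subgroups of $\Delta$ that are normal in $\Pi$. They form a neighbourhood basis of $1$ in $\Delta$.

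**Step 1: an integer-valued martingale.** For $N\in\mathcal N$, the groups $N\Pi_n$ decrease and have index at most $[\Delta:N]$. They are therefore eventually equal to a group $H_N$. Let $M_N(g)$ be the number of fixed points of $g$ on $\Pi/H_N$.

By (2.1), $M_N(g)$ is the average of $\chi_n$ over $gN$ for all large $n$. Consequently, if $N'\subset N$ in $\mathcal N$, then $M_N(g)$ is the average of $M_{N'}$ over $gN$. Also by (2.1),
$$\int M_N\,d\mu_\xi=1,\qquad \int M_N^2\,d\mu_\xi\in\mathbb Z. \tag{2.2}$$

**Step 2: the local density of $Z$.** We claim that
$$\frac{\mu_\xi(Z\cap gN)}{\mu_\xi(gN)}=h(\xi)M_N(g)\qquad(g\in\Pi^\xi,\ N\in\mathcal N). \tag{2.3}$$
Let $A\subset\Pi^\xi$ be a union of $N$-cosets that is invariant under conjugation by $\Delta$. Put $\xi_n=\varphi^{-n}(\xi)$. The map $\varphi^n$ carries $\Pi^{\xi_n}$ onto $\Pi_n\cap\Pi^\xi$ and multiplies measures by $d^{-n}$. The stabilizers of the $d^n$ points of level $n$ are $\Delta$-conjugate to $\Pi_n$. Therefore
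$$\mu_{\xi_n}(\varphi^{-n}A)=d^n\mu_\xi(A\cap\Pi_n)=\int_A\chi_n\,d\mu_\xi. \tag{2.4}$$

Fix $m$, and put $S=Z_m\cap\varphi^{-n}A$. Every element of $Z\cap A$ is $\Delta$-conjugate to an element of $\Pi_{n+m}\cap A\subset\varphi^n(S)$. The set $\varphi^n(S)$ is invariant under conjugation by $\varphi^n(\Delta)$, so it has at most $d^n$ conjugates under $\Delta$. Hence
$$\mu_\xi(Z\cap A)\le\mu_{\xi_n}(Z_m\cap\varphi^{-n}A). \tag{2.5}$$

Choose $N'\subset N$ in $\mathcal N$ such that $Z_m$ is a union of $N'$-cosets. By Lemma 2.2, for large $n$ the map $\Delta\to\Delta/N'\times\Delta/\varphi^{-n}(N')$ is onto. So $Z_m$ and $\varphi^{-n}A$ are independent for $\mu_{\xi_n}$. By (2.4), the right side of (2.5) equals $h_m(\xi_n)\int_AM_N\,d\mu_\xi$ for large $n$.

Take $n$ to be a large multiple of the period of $h_m$, and then let $m\to\infty$. We obtain
$$\mu_\xi(Z\cap A)\le h(\xi)\int_AM_N\,d\mu_\xi.$$
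The same inequality holds for $\Pi^\xi\setminus A$, and the two inequalities add up to an equality. So each is an equality. Both sides of (2.3) are invariant under $\Delta$-conjugation of $g$, and (2.3) follows.

Taking $A=\Pi^\xi$ in (2.5) and letting $m\to\infty$ also gives
$$h(\xi)\le h(\varphi^{-n}\xi)\qquad(n\ge0). \tag{2.6}$$

**Step 3: stabilization in one coset.** Suppose $h(\xi)>0$. By (2.3), $M_N\le1/h(\xi)$ on $\Pi^\xi$ for every $N$. The integers $\int M_N^2\,d\mu_\xi$ are therefore bounded. Choose $N$ for which this integer is largest. For $N'\subset N$, Step 1 gives
$$\int(M_{N'}-M_N)^2d\mu_\xi=\int M_{N'}^2\,d\mu_\xi-\int M_N^2\,d\mu_\xi\le0.$$
So $M_{N'}=M_N$ on $\Pi^\xi$. By (2.3), the functions $1_Z$ and $h(\xi)M_N$ have the same integral over every coset of every such $N'$. They are thus equal almost everywhere.

It follows that $M_N$ takes only the values $0$ and $1/h(\xi)$ on $\Pi^\xi$. In particular $1/h(\xi)$ is an integer. If $M_N(g)=0$, then $g\notin Z$, because $H_N$ contains some $\Pi_n$. If $M_N(g)\ne0$, the closed set $Z$ has full measure in $gN$, and so contains $gN$. Thus $Z\cap\Pi^\xi$ is open in $\Pi^\xi$. By compactness it equals $Z_n\cap\Pi^\xi$ for large $n$.

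**Step 4: (a) implies (b).** Let $O$ be the closure of the $\varphi$-orbit of $\xi$, and let $\eta\in O$. By periodicity, for each $m$ there is $n\ge0$ with $h_m(\eta)=h_m(\varphi^{-n}\xi)$. By (2.6), this gives $h(\eta)\ge h(\xi)$. The point $\xi$ also lies in the orbit closure of $\eta$, so $h$ is constant on $O$.

By Step 3, the increasing open subsets $\{\eta\in O:h_n(\eta)=h(\xi)\}$ cover $O$. Hence $h_n=h_{n+1}$ on $O$ for a single $n$. The set
$$V=\{\eta\in Q: h_n(\varphi^j\eta)=h_{n+1}(\varphi^j\eta)\text{ for all }j\in\mathbb Z\}$$
is invariant, contains $\xi$, and is clopen by periodicity. Over $V$, the open set $Z_n\setminus Z_{n+1}$ has measure zero in each coset, so it is empty. Since $Z_{j+1}=\bigcup_{a\in\Delta}a\varphi(Z_j)a^{-1}$, induction gives $Z_j=Z_{j+1}$ over $V$ for all $j\ge n$.

**Step 5: the remaining assertions.** If (b) holds, then $h(\xi)=h_n(\xi)\ge d^{-n}$, which gives (a).

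Assume (a) and (b), and let $g\in\Pi^\xi$. Suppose a point $u=a\Pi_j$ of level $j$, with $a\in\Delta$, lies below a fixed point of $g$ on level $j+n$. Then $a^{-1}ga=\varphi^j(g')$, where $g'\in Z_n$ lies over $V$. So $g'\in Z$, and $u$ lies below fixed points of $g$ on all higher levels.

Choose $N\in\mathcal N$ inside $\Pi_j$. Every such $u$ is the image of a fixed point of $g$ on $\Pi/H_N$, so there are at most $M_N(g)\le1/h(\xi)$ of them. Thus $\chi_{j+n}(g)\le d^n/h(\xi)$, which proves (c).

Clearly (c) implies (d). Cauchy–Schwarz gives $h_n(\xi)\ge1/R_n(\xi)$, so (d) implies (a).

Finally, $h$ is nonnegative and upper semicontinuous, so it is continuous at its zeros. By (b), it is locally constant at all other points. ∎

## 3. Proofs of Theorems A and B

### The self-embedding attached to $f$

Let $\Omega$ be an algebraic closure of $k(t)$, so that $\Pi=\operatorname{Aut}(\Omega/k(t))$. Choose $t_1\in X(\Omega)$ with $f(t_1)=t$. This point is also generic, so there is a $\bar k$-automorphism $\tau$ of $\Omega$ with $\tau(t)=t_1$. Put
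$$\varphi(g)=\tau g\tau^{-1}.$$
Then $\Pi_n$ is the stabilizer of $\tau^n(t)$, and level $n$ is the $\Pi$-set $f^{-n}(t)$.

Let $\Pi^{\rm geo}$ be the kernel of the surjection $\Pi\to G_k$. Since $g$ and $\varphi(g)$ agree on $\bar k$, we have $\Delta\subset\Pi^{\rm geo}$.

On $\bar k(t)$, the map $\tau^{-1}$ is $f^*$. So a finite Galois extension $L/\bar k(t)$ is an invariant cover exactly when $L=\bar k(t)\cdot\tau^{-1}(L)$. Equivalently, the corresponding subgroup of $\Pi^{\rm geo}$ is stable. Every stable subgroup of $\Pi^{\rm geo}$ contains $\Delta$, by Lemma 2.2(1). Every stable subgroup of $\Pi$ meets $\Pi^{\rm geo}$ in a stable subgroup. Hence $\Gamma=\Pi^{\rm geo}/\Delta$.

For any $\xi\in Q$ above $\sigma$, we therefore have
$$\theta(\sigma)=\int_\Gamma h(\gamma\xi)\,d\gamma. \tag{3.1}$$
In particular, $\theta$ is continuous.

### Frobenius elements

When $k$ is a number field, discard finitely many primes and use a smooth model of $X$, with geometrically irreducible fibres, on which $f$ is finite.

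Let $x\in X(\mathbb F)$. Let $A_x\subset k(t)$ be the local ring at the underlying closed point, and let $B_x$ be its integral closure in $\Omega$. Extend the evaluation map $A_x\to\mathbb F$ to a homomorphism $B_x\to\bar{\mathbb F}$. Since $A_x$ is normal, the decomposition group surjects onto the Galois group of the residue field. So some $g_x\in\Pi$ induces $z\mapsto z^{\#\mathbb F}$ on $\bar{\mathbb F}$.

As $f$ is finite, the points of $f^{-n}(t)$ are defined over $B_x$. Reduction gives a map $f^{-n}(t)\to f^{-n}(x)$ that carries the action of $g_x$ to that of Frobenius. It is a bijection for $x$ outside a proper closed subset depending on $n$. Since $\operatorname{Per}(f,X(\mathbb F))=\bigcap_nf^n(X(\mathbb F))$, we obtain the first two of the following facts.

- (i) If some choice of $g_x$ lies in $Z$, then $x$ is periodic. This holds even if the iterates of $f$ are ramified over $x$.
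- (ii) If $x$ is periodic and lies outside a proper closed subset depending on $n$, then $g_x\in Z_n$.
- (iii) If $x=f^n(y)$ with $y\in X(\mathbb F)$, then $\varphi^n(g_y)$ is a valid choice of $g_x$.

For (iii), transport the homomorphism $B_y\to\bar{\mathbb F}$ by $\tau^n$, and restrict it to $B_x\subset\tau^n(B_y)$.

We also use the geometric Chebotarev theorem, a standard consequence of the Lang–Weil estimate. If $U\subset\Pi$ is clopen and invariant under conjugation, then the proportion of $x\in X(\mathbb F)$ with $g_x\in U$ equals the measure of $U$ in the coset above $\sigma_{\mathbb F}$, up to $O_U((\#\mathbb F)^{-1/2})$.

*Proof of Theorem A.* Fix $\varepsilon>0$. By Theorem 2.1, the set $V=\{h\ge\varepsilon\}$ is clopen in $Q$. It is invariant under conjugation. By compactness and Dini's theorem, there is $n$ such that $Z=Z_n$ over $V$ and $h_n<h+\varepsilon$ everywhere.

Let $U$ be the part of $Z_n$ lying over $V$. Then $U$ is clopen and invariant under conjugation, and
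$$U\subset Z\subset Z_n,\qquad \mu_\xi(Z_n\setminus U)<2\varepsilon\quad\text{for every }\xi.$$
Apply Chebotarev's theorem to $U$ and $Z_n$. With (i) and (ii), it gives $|a(\mathbb F)-\theta(\sigma_{\mathbb F})|\le2\varepsilon+o(1)$. ∎

*Proof of Theorem B(2).* Here $Q=G_k$ and $h=\theta$. The $\Delta$-orbits on pairs of points of level $n$ correspond to the geometric components of $\{f^n(x)=f^n(y)\}$. Theorem 2.1 gives the possible values of $\theta$ and the equivalence of the first two conditions.

If $\theta(\sigma)>0$, then $Z=Z_n$ over a clopen neighbourhood of $\sigma$, which we may enlarge to be invariant under conjugation. By (iii) and (i), every point of $f^n(X(\mathbb F))$ is periodic when $\mathbb F$ is large and $\sigma_{\mathbb F}$ lies in this neighbourhood.

Conversely, the third condition gives $a(\mathbb F)\ge(\deg f)^{-n}$ for these $\mathbb F$. Frobenius elements of large fields are dense in $G_k$, so Theorem A gives $\theta(\sigma)>0$. ∎

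*Proof of Theorem B(3).* Since $\chi_n(1)=d^n$ is unbounded, Theorem 2.1 gives $h(1)=0$.

Let $W$ be the subgroup of $\Pi^{\rm geo}$ acting trivially on all levels. Then $W\subset\varphi(W)$. For a stable subgroup $N$ of $\Pi^{\rm geo}$, the image of $W$ in the finite group $\Pi^{\rm geo}/N$ is thus $\varphi$-invariant, and $NW$ is stable. The hypothesis gives $NW=\Pi^{\rm geo}$. Hence $\Delta W=\Pi^{\rm geo}$. As $ZW=Z$, we get $\theta(1)=h(1)=0$. ∎

*Proof of Theorem B(4).* Let $N_n$ be the kernel of $\Delta$ on level $n$. Then $N_{n+1}=\bigcap_{a\in\Delta}a\varphi(N_n)a^{-1}$. If $N_n=N_{n+1}$, the sequence would be constant from then on, contradicting the transitivity of $\Delta$ on all levels. So $N_n$ acts nontrivially on the $d$ children of some point of level $n$, and by normality on the children of every such point. The group it induces there is normal in $A_d$ or $S_d$, and hence is 2-transitive.

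Let $u,v$ be fixed points of $g$ on level $n$. By 2-transitivity, $N_n$ has at most two orbits on $\text{children}(u)\times\text{children}(v)$, and exactly two if $u=v$. Two orbits cannot have equal size. Otherwise each would define a 2-design with $\frac d2(\frac d2-1)=\lambda(d-1)$ for an integer $\lambda$, which is impossible for $d>2$. So $g$ preserves all these orbits.

By (2.1), the average of $\chi_{n+1}^2$ over $gN_n$ is at least $\chi_n(g)^2+\chi_n(g)$. Thus $R_{n+1}\ge R_n+1$, and $h\equiv0$ by Theorem 2.1. ∎

*Proof of Theorem B(1).* Rationality follows from (3.1).

Let $X=\mathbb P^1$ and $d\ge2$, and suppose $f$ is not affine. Let $Y\to\mathbb P^1$ be an invariant cover with group $G$. It suffices to bound $|G|$ in terms of $\deg f$. The map $\tau^{-1}$ defines a lift $\tilde f:Y\to Y$ of $f$, with the same degree and separable degree, and
$$\tilde f\circ\gamma=\varphi(\gamma)\circ\tilde f\qquad(\gamma\in G), \tag{3.2}$$
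where $\varphi$ is an automorphism of $G$. By Riemann–Hurwitz, $Y$ has genus at most one. As $f$ is not Lattès, $Y=\mathbb P^1$.

Let $S_0$ be the set of points with fewer than $d$ preimages under $\tilde f$, so that $1\le|S_0|\le2d-2$. Put $S_{i+1}=S_0\cup\tilde f^{-1}(S_i)$. By (3.2), these increasing sets are $G$-invariant. If $|S_2|\ge3$, then $|G|\le|S_2|^3$ is bounded.

Otherwise the chain has stabilized, and $\tilde f^{-1}(S_2)\subset S_2$. If $|S_2|=2$, then $\tilde f$ is conjugate to $y^{\pm e}$, which is excluded. So we may take $S_2=\{\infty\}$. Then $\tilde f$ is a polynomial and $G$ consists of maps $y\mapsto\alpha y+\beta$. Let $T\subset G$ be the subgroup of translations, which is characteristic.

For $v\in T$, (3.2) gives $\tilde f(y+v)-\tilde f(y)=\tilde f(v)-\tilde f(0)$. If $|T|>\deg f$, this holds identically in $v$, so $\tilde f-\tilde f(0)$ is additive, which is excluded. If $1<|T|\le\deg f$, then $G/T$ acts freely on $T\setminus\{0\}$, so $|G|<(\deg f)^2$.

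If $T$ is trivial, we may assume $G$ is generated by $y\mapsto\zeta y$. Then $\tilde f(\zeta y)=\zeta^r\tilde f(y)$ for some $r$. Since $\tilde f$ is not a monomial, $|G|\le\deg f$. ∎

## 4. Quadratic maps

Throughout this section the characteristic is not 2. Call a quadratic map *special* if it is Lattès or is conjugate to $x^{\pm2}$ or $x^2-2$.

Let $v_1,v_2$ be the critical values of a quadratic map $f$. Let $\iota$ be the involution with $f\circ\iota=f$; its fixed points are the critical points. The curve $f^n(x)=f^n(y)$ is the union of the diagonal and the curves
$$C_m:\ f^m(x)=\iota f^m(y)\qquad(0\le m<n).$$

Say that $f$ is *colliding* if $\iota v_1=v_2$, that is, if $f^2(c_1)=f^2(c_2)$. Over any field over which it and its critical points are defined, a colliding map is conjugate to
$$f_a(x)=\frac{x^2+a}{x^2-a},\qquad a\ne0.$$
Conjugation by $-1/x$ exchanges $f_a$ and $f_{-1/a}$. We have $f_a(x)=-f_a(y)$ exactly when $xy=\pm a$. So $C_{m+1}$ is the union of the two curves
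$$D_m^\pm:\ f_a^m(x)f_a^m(y)=\pm a.$$

We call $A$ a *left factor* of $A\circ A'$. The left factors of a separable map correspond to the block systems of its monodromy group. The next lemma is due to Fried [Fr].

**Lemma 4.1.** *Let $A,B\in\bar k(x)$ be separable, with $A(x)=B(y)$ reducible. Then they have left factors $A_1,B_1$, of degree greater than one and with the same Galois closure, such that $A_1(x)=B_1(y)$ is reducible.*

*Proof.* Components correspond to Galois orbits on $A^{-1}(t)\times B^{-1}(t)$. The number of orbits is unchanged if one of the two sets is replaced by its quotient by the kernel of the action on the other. Repeat until the two kernels agree. ∎

**Lemma 4.2.** *If $f$ is neither special nor colliding, every $C_n$ is geometrically irreducible.*

*Proof.* Suppose $n\ge1$ is minimal with $C_n$ reducible. Fix a point $u$ of level $n$, and let $T_m$ be the fibre of $f^m$ containing $u$. By minimality, each set $T_m\setminus T_{m-1}$ with $1\le m\le n$ is an orbit of the stabilizer of $u$. A block containing $u$ is a union of such orbits and $\{u\}$, and its size is a power of 2. It therefore equals some $T_m$. So the left factors of $f^n$ are the iterates of $f$, up to Möbius maps on the right.

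By Lemma 4.1, there are $l,m\le n$ such that $f^l$ and $\iota f^m$ have the same Galois closure and $f^l(x)=\iota f^m(y)$ is reducible. Minimality gives $\max(l,m)=n$. Comparing degrees, $f^n$ and $\iota f^n$ have the same Galois closure. In other words, $\iota$ lifts to the Galois closure $\pi:E\to\mathbb P^1$ of $f^n$.

Since $f$ is not conjugate to $x^{\pm2}$, at most one critical value is critical. As $f$ is not colliding, $\iota$ does not preserve $\{v_1,v_2\}$. Hence $n\ge2$.

The map $f\circ\pi$ is Galois, so it is the Galois closure of $f^{n+1}$. Let $G_m$ be the geometric monodromy group of $f^m$, and let $r_m(z)$ be the order of its inertia groups over $z$. Then
$$|G_{n+1}|=2|G_n|,\qquad r_{n+1}(f(z))=e_f(z)\,r_n(z). \tag{4.1}$$
The kernel of $G_{n+1}\to G_n$ is normal of order 2. By transitivity, its generator exchanges every pair of siblings on level $n+1$.

*Case 1: $r_{n+1}(b)>r_n(b)$ for some $b$.* The inertia groups over $b$ then contain this generator. So every point of $f^{-(n+1)}(b)$ is critical for $f$, and $f^{-n}(b)\subset\{v_1,v_2\}$. The set $f^{-n}(b)$ is $\iota$-invariant, so it consists of a single critical point, say $v_1$. The set $f^{-(n-1)}(b)=\{f(v_1)\}$ is also $\iota$-invariant. So the critical value $f(v_1)$ is critical, and $b=f(v_1)=v_1$.

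We may thus take $f=x^2+c$ with $c\ne0$, and then $r_{n+1}=r_n$ on $\mathbb A^1$. Let $B$ be the set of finite branch points of $f^n$. Then $c\in B=-B$. By (4.1), $f(B)\subset B$ and $f^{-1}(B)\subset B\cup\{0\}$. Thus $2|B|-1\le|B|+1$, and $B=\{\pm c\}$. This forces $f(c)=-c$, so $c=-2$, a contradiction.

*Case 2: $r_{n+1}=r_n$.* Riemann–Hurwitz for $\pi$ and $f\circ\pi$, with (4.1), shows that $E$ has genus one. The groups $G_m$ are 2-groups, so the common ramification type is $(2,2,2,2)$ or $(2,4,4)$.

Let $T\subset T'$ be the translation subgroups of the deck groups of $\pi$ and $f\circ\pi$. Then $E/T$ and $E/T'$ are cyclic covers of $\mathbb P^1$ with the same branch points and ramification indices. For both types, these data determine a cyclic cover. So $E/T\to E/T'$ exhibits $f$ as a Lattès map, a contradiction. ∎

**Lemma 4.3.** *If $a\ne\pm1$ and $f=f_a$ is not Lattès, every $D_n^\pm$ is geometrically irreducible.*

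*Proof.* The critical values are $\pm1$. Put $w_m=f^m(1)$. Then $w_1=(1+a)/(1-a)\ne\pm1$ and $f(\pm a)=-w_1$.

If $w_1=\pm a$, the set $S=\{\pm1,\pm a\}$ satisfies $f^{-1}(S)=S\cup\{0,\infty\}$. The double cover branched over $S$ is then invariant, so $f$ is Lattès. It therefore suffices to show that reducibility forces $w_1=\pm a$.

Take $n$ minimal such that $D_n^+$ or $D_n^-$ is reducible, and let $j(x)=\pm a/x$ with the corresponding sign. Define $u$ and $T_m$ as before. For $2\le m\le n$, the set $T_m\setminus T_{m-1}$ consists of two orbits of the stabilizer of $u$, each a fibre of $f^{m-2}$. So a block that contains $u$ and lies in $T_m$ but not in $T_{m-1}$ contains a fibre of $f^{m-2}$. Its stabilizer acts transitively on it, so it is a union of such fibres.

Every left factor of $f^n$ therefore has the form $f^l\circ A$, where $A$ is a left factor of $f^2$. The map $f^2$ is Galois with Klein four group, and is branched over $1,-1,w_1$. So the branch locus of a nontrivial left factor of $f^n$ is either a two-element subset of $\{1,-1,w_1\}$, or a set $\{1,-1,w_1,\dots,w_s\}$ with $s\ge1$.

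By Lemma 4.1, $B=j(B')$ for two such sets $B,B'$. If they have two elements, then $B'$ contains $1$ or $-1$. So $B$ contains $a$ or $-a$, and $w_1=\pm a$.

Otherwise $B$ contains both $a$ and $-a$. Say $\{w_l,w_m\}=\{\pm a\}$ with $1\le l<m$. Then $w_{l+1}=-w_1$, so $w_{l+2}=w_2$ and $w_2$ is periodic. Distinct periodic points cannot have the same image. Hence $l=1$, and $w_1=\pm a$. ∎

*Proof of Theorem C.* On the coset of $\Pi$ above $\sigma$, the function $\chi_n$ has mean 1. Its second moment $s_n$ is the number of $\sigma$-stable components of $f^n(x)=f^n(y)$. By Cauchy–Schwarz, $\theta(\sigma)\ge1/\sup s_n$. Also, a $\sigma$-stable component of $C_{m+1}$ maps onto one of $C_m$.

*The exception (a).* The components of $C_1$ are the graphs of two involutions. In the normal form these are $\pm a/x$, and $f$ sends their fixed points to $\infty$ and $0$ respectively. Since $\sigma$ exchanges the critical points, it exchanges these components. So $s_n=2$ for $n\ge1$, and $\theta(\sigma)\ge1/2$. Equality holds because $\chi_1\in\{0,2\}$.

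*The exception (b).* Exactly one critical point of $f_1$ is periodic. So the critical points of $f$ are $k$-rational, and we may take $f=f_1$. The curve $C_2$ consists of the four curves $y=\pm ix$ and $y=\pm i/x$, where $i^2=-1$. If $\sigma(i)=-i$, none of them is $\sigma$-stable. Then $s_n=4$ for $n\ge2$, and $\theta(\sigma)\ge1/4$. Equality holds because $f^2$ is Galois over $k$, so that $\chi_2\in\{0,4\}$.

*The other cases, when $\Gamma=1$.* By Theorem B(2), we must show that $s_n$ is unbounded. If $f$ is not colliding, this follows from Lemma 4.2.

If $f$ is colliding, then $\sigma$ fixes the critical points, so we may take $f=f_a$ over the fixed field of $\sigma$. For $a\ne\pm1$, apply Lemma 4.3.

There remains $f=f_1$ with $\sigma(i)=i$. The branch points of $f^m$ lie in $\{\pm1,\infty\}$, and those of $i/f^m$ lie in $\{\pm i,0\}$. These sets are disjoint, so Lemma 4.1 shows that each curve $f^m(x)f^m(y)=i$ is irreducible. It is a $\sigma$-stable component of $C_{m+2}$.

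*The other cases, when $\Gamma\ne1$.* Take any nontrivial invariant cover, with group $G$ and lift $\tilde f$. It has genus zero, and $\tilde f$ is not Lattès, because $f$ is not. By (3.2), $G$ preserves the critical points and the critical values of $\tilde f$, and does not contain its deck involution.

If $\tilde f=y^{\pm2}$, then $G$ is cyclic or dihedral and preserves $\{0,\infty\}$. The quotient $f$ is then conjugate to $x^{\pm2}$ or $x^2-2$, which is excluded.

So, placing the critical points at $0$ and $\infty$, some critical value differs from both. An element $y\mapsto\lambda y$ of $G$ then has $\lambda^2=1$, and $\lambda=-1$ is the deck involution. Hence $G=\{1,\gamma\}$, where $\gamma$ commutes with $\tilde f$ and exchanges its critical points. In particular $|\Gamma|=2$, and $\tilde f$ is not conjugate to $x^2-2$.

Suppose $\tilde f=f_a$. Then $\gamma$ exchanges $0$ with $\infty$ and $1$ with $-1$, so $\gamma=-1/y$. Commutation gives $a^2=-1$. Then $w_1=a$, so $\tilde f$ is Lattès, a contradiction.

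Lemma 4.2 thus applies to $\tilde f$. Since $\Delta$ is the absolute Galois group of the cover, it has exactly $n+1$ orbits on pairs of points of level $n$. They are distinguished by the number of steps after which the two points merge, so all are preserved by $\Pi$. Hence $R_n\equiv n+1$, and $h\equiv0$. ∎

## 5. Proof of Theorem D

For odd $d\ge3$, consider the Rédei function
$$R(y)=\frac{(1+y)^d-(1-y)^d}{(1+y)^d+(1-y)^d}.$$
It is odd, and in the coordinate $z=(1+y)/(1-y)$ it is $z\mapsto z^d$. For rational $\lambda>0$, define $f\in\mathbb Q(x)$, of degree $d$, by
$$f(y^2)=(\lambda R(y))^2.$$

The function $R(y)/y$ is positive and bounded away from zero on $(0,\infty)$. For large $\lambda$ we therefore have $f(x)>x$ for all $x>0$, and the critical point $1$ has an infinite orbit. For $d=3$ we have $R(y)=y(y^2+3)/(3y^2+1)$. Here $\lambda=3$ works, and gives the map in the theorem.

Fix $\epsilon\in\{\pm1\}$. Let $g\in\Pi$ satisfy
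$$g(\sqrt t)=\epsilon\sqrt t,\qquad g(\eta)=\eta^{-\epsilon}\ \text{ whenever }\eta^d=1.$$
Put $w=(\lambda+\sqrt t)/(\lambda-\sqrt t)$, so that $g(w)=w^\epsilon$. If $z^d=w$, then $g(z)=\zeta z^\epsilon$ with $\zeta^d=1$. Replacing $z$ by $\eta z$ replaces $\zeta$ by $\eta^{-2\epsilon}\zeta$. Since $d$ is odd, we can arrange that $g(z)=z^\epsilon$.

Then $y=(z-1)/(z+1)$ satisfies $g(y)=\epsilon y$ and $\lambda R(y)=\sqrt t$. So $t'=y^2$ is a preimage of $t$ fixed by $g$, and $g(\sqrt{t'})=\epsilon\sqrt{t'}$. By induction, $g$ fixes a point on every level.

Taking $\epsilon=-1$ gives $\theta(\sigma)\ge1/2$ whenever $\sigma$ fixes the $d$-th roots of unity, and in particular for $\sigma=1$. For $d=3$, every other $\sigma$ inverts them, and we take $\epsilon=1$.

Chebyshev and Lattès maps, and more generally maps with Euclidean orbifold, have finite critical orbits. So $f$ contradicts the conjecture. ∎

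For prime $d$ the martingale condition holds [BJKL], so these examples also refute the form of the conjecture stated in [R2].

## 6. Primes dividing orbits

As in (2.5), the idea is to move the root far up the tree of preimages. We then need primes of odd multiplicity, which finiteness theorems for curves supply as in [J1]. We do not need these primes to be primitive divisors.

**Lemma 6.1.** *There is a sequence $\varepsilon_m\to0$ with the following property. Let $H$ be a group of automorphisms of the $d$-ary rooted tree of height $m$, where $d\ge2$. Suppose that on each level $j=1,\dots,m$ it induces a transitive group containing a transposition. Then the proportion of elements of $H$ fixing a point of level $m$ is at most $\varepsilon_m$.*

*Proof.* Let $p_j$ be the proportion fixing a point of level $j$, and put $p=p_m>0$. A transposition on level $j$ must exchange two siblings. The transpositions in the induced group generate a normal subgroup $N=\prod_B\operatorname{Sym}(B)$. Here the sets $B$ form a block system, and each consists of at least two siblings.

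Let $\nu(g)$ be the number of blocks preserved by $g$. It has mean 1, and it is positive with probability at least $p$. By Markov's inequality, $1\le\nu(g)\le2/p$ with probability at least $p/2$.

For such $g$, every element of $gN$ fixes a point of level $j-1$. At least a third of each $\operatorname{Sym}(B)$ consists of derangements, so a proportion at least $3^{-2/p}$ of $gN$ fixes no point of level $j$. Thus $p_{j-1}-p_j\ge\frac p2\,3^{-2/p}$. Summing over $j$ gives $\frac p2\,3^{-2/p}\le1/m$, which proves the lemma. ∎

*Proof of Theorem E.* For $\beta\in\mathbb P^1(\bar K)$, let $\delta_m(\beta)$ be the probability that an element of $\operatorname{Gal}(\bar K/K(\beta))$ fixes a point of $f^{-m}(\beta)$. By Chebotarev's theorem, $\delta_n(b)$ is the density of primes $\mathfrak p$ with $b\in f^n(\mathbb P^1(\mathbb F_{\mathfrak p}))$. For each $n$, this set contains all but finitely many of the primes in the theorem. So it suffices to prove that $\delta_n(b)\to0$.

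The union bound gives
$$\delta_{n+m}(b)\le\sum_\beta\delta_m(\beta), \tag{6.1}$$
where $\beta$ runs over representatives of the Galois orbits on $f^{-n}(b)$. The number of terms is bounded, by eventual stability.

Eventual stability also gives $n_0$ such that, for each $\beta_0\in f^{-n_0}(b)$ and all $n$, the set $f^{-n}(\beta_0)$ consists of $d^n$ points that are conjugate over $K(\beta_0)$. By (6.1) and Lemma 6.1, it is enough to prove the following.

> **Claim.** Fix such a $\beta_0$ and $j\ge1$. For all large $n$ and all $\beta\in f^{-n}(\beta_0)$, the Galois group of $f^{-j}(\beta)$ over $K(\beta)$ contains a transposition.

By conjugacy, it suffices to find one such $\beta$ for each large $n$.

Let $c$ be the given critical point, and put $v=f^j(c)$. By hypothesis, the fibre of $f^j$ over $v$ has a double point at $c$ and is otherwise simple. Let $L$ be a number field containing $K$, $c$ and $f^{-3}(\beta_0)$. Choose six finite points $z_1,\dots,z_6\in f^{-3}(\beta_0)$.

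Let $S$ be a finite set of primes of $L$ such that, outside $S$:

- $f$ has good reduction, and the $z_l$ are integral;
- distinct points of $f^{-3}(\beta_0)$ have distinct reductions, and so do distinct points of $f^{-j}(v)$.

Write $i_{\mathfrak p}(x,y)=\operatorname{ord}_{\mathfrak p}(x_0y_1-x_1y_0)$, using primitive homogeneous coordinates and a fixed extension of the valuation. For $\mathfrak p\notin S$, Gauss's lemma gives
$$i_{\mathfrak p}(f^n(x),\beta_0)=\sum_{z\in f^{-n}(\beta_0)}i_{\mathfrak p}(x,z). \tag{6.2}$$

Suppose $n\ge3$ and $i_{\mathfrak p}(f^n(v),\beta_0)$ is even for all $\mathfrak p\notin S$. Apply (6.2) to $f^3$ and $x=f^{n-3}(v)$. At most one term is nonzero, so every term is even. Apart from finitely many $n$, the product $\prod_l(x-z_l)$ is then a nonzero element of $L$ with even valuation outside $S$. It lies in one of finitely many square classes.

So $x$ gives an $L$-point on one of finitely many genus two curves $y^2=\kappa\prod_l(x-z_l)$. The orbit of $v$ is infinite, so by Faltings's theorem [Fa] this happens for only finitely many $n$.

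Hence for large $n$ there is $\mathfrak p\notin S$ with $i_{\mathfrak p}(f^n(v),\beta_0)$ odd. Group the terms of (6.2), for $x=v$, into orbits of the local Galois group. The orbit of $\beta$ contributes an integer multiple of $i_{\mathfrak P}(v,\beta)$, where $\mathfrak P$ is the corresponding prime of $L(\beta)$ with its normalized valuation. So $i_{\mathfrak P}(v,\beta)$ is odd for some $\beta\in f^{-n}(\beta_0)$ and some $\mathfrak P\mid\mathfrak p$.

The fibres of $f^j$ over $\beta$ and $v$ have the same reduction at $\mathfrak P$. So exactly two points $z,z'$ of $f^{-j}(\beta)$ reduce to $c$. The other points have distinct reductions, and inertia fixes them.

Both $f^j$ and its reduction have local degree 2 at $c$. Therefore $2\,i_{\mathfrak P}(c,z)=i_{\mathfrak P}(v,\beta)$, which is odd. So $z$ is ramified over $L(\beta)$ at $\mathfrak P$, and inertia exchanges $z$ and $z'$. This proves the claim and the theorem. ∎

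*Proof of Corollary F.* The critical point $0$ has an infinite orbit, and the other critical point $\infty$ is fixed.

Suppose first that $b$ is not periodic. Then $(f,b)$ is eventually stable by a theorem of Jones and Levy [JL]. We recall the argument in this case.

If $\operatorname{ord}_2b<0$, the roots of $f^n-b$ have negative valuations with sum $\operatorname{ord}_2b$. So there are at most $|\operatorname{ord}_2b|$ irreducible factors.

Otherwise put $P(x)=f^2(x+b)-b$. Then $P\equiv x^4\pmod2$ and $P(0)\ne0$. By induction, $\operatorname{ord}_2P^n(0)=\operatorname{ord}_2P(0)$. Every monic irreducible factor of the iterate $P^n$ has even constant term, so there are at most $\operatorname{ord}_2P(0)$ factors. In both cases Theorem E applies.

Now suppose $b$ is periodic, with cycle $C$. For almost all $p$, the point $a$ is not in $C$ modulo $p$. If its orbit enters $C$ modulo $p$, it first meets $-b'$ for some $b'\in C$. These finitely many points $-b'$ are not periodic and are not in the orbit of $a$. The first case applies to each of them. ∎
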